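\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\const}{\mathrm{const}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{{\bf Existence of analytic V-states with boundary components\\ of arbitrary shape}}
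\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A V-state is a vortex patch of the 2D Euler equation that rotates rigidly. We prove that, for every angular velocity in $(0,\frac12)$, every smooth Jordan curve can be approximated in any $C^k$ norm by a boundary component of a V-state with analytic boundary. For the remaining angular velocities it is known that only circles occur. Our V-states have finitely many components. The one that follows the given curve is a thin annulus, and we show that in general it cannot be replaced by a filled one. The proof combines point vortex equilibria with prescribed streamlines, a lamination of the vorticity, and degree theory.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The equations}

The vorticity $\omega$ of an ideal incompressible fluid filling the plane solves
\begin{equation}\label{euler}
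\partial_t\omega+\nabla^\perp\psi\cdot\nabla\omega=0,\qquad \psi=\Phi*\omega,\qquad \Phi(x)=\frac1{2\pi}\log|x|,
\end{equation}
where $\nabla^\perp=(-\partial_2,\partial_1)$. Bounded, compactly supported data generate unique global weak solutions \cite{Yud}.

By a \emph{patch} we mean a bounded open set $D$, equal to the interior of its closure, whose boundary consists of finitely many disjoint $C^1$ Jordan curves. The patch is \emph{analytic} if these curves are real analytic. We do not assume that $D$ or its complement is connected, but the vorticity $\one_D$ has the same value $1$ on all the components.

A patch is a \emph{V-state} with angular velocity $\Omega$ if the solution of \eqref{euler} with datum $\one_D$ rotates rigidly about some point with that angular velocity. When the point is the origin, this holds if and only if the relative stream function
\begin{equation}\label{Psi}
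\Psi_D=\Phi*\one_D-\frac{\Omega}{2}|x|^2
\end{equation}
is constant on each component of $\partial D$. This paper asks which curves can be such components.

\subsection{Historical background}

Disks, annuli and Kirchhoff's ellipses are explicit V-states. Deem--Zabusky \cite{DZ} computed $m$-fold symmetric ones, and Burbea \cite{Bur} obtained them by bifurcation from the disk. Near the disk they are smooth and convex by Hmidi--Mateu--Verdera \cite{HMV}, and analytic by Castro--C\'ordoba--G\'omez-Serrano \cite{CCG}. Hassainia--Masmoudi--Wheeler \cite{HMW} continued these branches globally within the class of polar graphs.

Information on shapes far from the explicit solutions is recent. Castro-L\'opez--G\'omez-Serrano \cite{CG} gave a computer-assisted construction of an analytic, non-convex, $6$-fold V-state, and their result is the starting point of the present work. Huang--Tong--Zheng \cite{HTZ} then constructed $m$-fold V-states with right-angled corners for all $m\ge12$.

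V-states with other topologies are also known. Doubly connected ones bifurcate from annuli (de la Hoz--Hmidi--Mateu--Verdera \cite{dHMV}). Disconnected ones arise by desingularizing point vortices (Turkington \cite{Tur}, Hmidi--Mateu \cite{HM}, Hassainia--Wheeler \cite{HW}). Xue--Zhan \cite{XZ} found V-states with any number of small holes; see also Baroncini--Cantero--Garc\'ia--Hassainia--Mateu \cite{BCGHM} for sign-changing configurations. The surveys \cite{Gar,Hm} contain many more references. To our knowledge, whenever the shape of a boundary component has been determined, it has turned out to be star-shaped.

In the opposite direction, G\'omez-Serrano--Park--Shi--Yao \cite{GPSY} proved that a V-state with $\Omega\le0$ or $\Omega\ge\frac12$, connected or not, is radially symmetric about some point. For $0<\Omega<\frac12$, Park \cite{Park} obtained quantitative restrictions on simply connected V-states, and Wang--Zhang--Zhou \cite{WZZ} showed that the only singularities of a Lipschitz V-state are right angles.

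\subsection{Runge approximation and lamination}

Hilbert's lemniscate theorem \cite[Section 5.5]{Ran} says that the streamlines of finitely many point vortices can approximate any Jordan curve. Those vortices, however, are not at rest. Enciso--Peralta-Salas \cite{EP1,EP2} developed Runge approximation into a method for realizing prescribed level sets and vortex lines, and we follow their strategy of approximating a local solution by a global one. Our global problem is nonlinear, since the vortices that generate the approximating field must themselves be in equilibrium. We solve it by unfolding a known equilibrium on two nested polygons, see Celli--Lacomba--P\'erez-Chavela \cite{CLP}.

The second tool is lamination: a fractional value of the vorticity is replaced by thin layers on which it equals $0$ or $1$. Approximating a density by characteristic functions is classical, but here the layers must form an exact solution. Enciso--Fern\'andez--Nualart \cite{EFN} recently obtained steady flows with finitely valued vorticity by perturbing a smooth reference flow, while Radu--Stevenson \cite{RS} go the other way and desingularize rotating patches. In our setting the main obstacle is that the laminated region contains stagnation points.

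\subsection{Main theorem, sketch of the proof and organization of the paper}

\begin{theorem}\label{main}
Let $0<\Omega<\frac12$, $k\ge1$ and $\eta>0$. Let $\gamma_1,\dots,\gamma_J:\T\to\R^2$ be smooth embeddings that bound pairwise disjoint closed domains. Then there is an analytic V-state $D$ with angular velocity $\Omega$ and the following property. For each $j$, one connected component of $D$ is an annulus whose two boundary curves have parametrizations within distance $\eta$ of $\gamma_j$ in $C^k(\T)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
After a translation and a $C^k$-small perturbation, the curves are analytic and lie in the open first quadrant. Proposition \ref{equilibrium} provides a point vortex equilibrium with streamlines close to them, and Theorem \ref{lamination} turns it into a sequence of V-states. These are analytic by Proposition \ref{analytic}, and they have the required components by Proposition \ref{shape}.
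\end{proof}

\begin{corollary}
Let $\Omega\in\R$. If $0<\Omega<\frac12$, the boundary components of analytic V-states with angular velocity $\Omega$ are $C^\infty$-dense among smooth Jordan curves. Otherwise they are all circles.
\end{corollary}

\begin{proof}
The first statement follows from Theorem \ref{main}, and the second from the theorem of \cite{GPSY} quoted above.
\end{proof}

Thus a boundary component need not be star-shaped. For instance, it can outline a spiral with any number of turns. The V-states that we construct are disconnected, and they have further components inside each $\gamma_j$. We make no claim of universality for simply connected V-states. In fact, at a fixed angular velocity such a claim is false, and additional structure inside the curve cannot be avoided.

\begin{proposition}\label{obstruction}
Let $0<\Omega<\frac12$ and let $\gamma:\T\to\R^2$ parametrize a non-convex polygon. There is $\eta>0$ with the following property. If a boundary component of a V-state $D$ with angular velocity $\Omega$ has a parametrization within uniform distance $\eta$ of $\gamma$, then $\one_D$ is not constant inside that component.
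\end{proposition}

The proof of Theorem \ref{main} starts from the identity $\Delta\Psi_D=\one_D-2\Omega$. In the rotating frame, a region of vorticity $2\Omega$ is irrotational. Inside such a region, a small patch acts as a positive point vortex and a small hole acts as a negative one. Both signs are therefore available precisely when $0<\Omega<\frac12$.

After the preliminaries of Section \ref{Sec:Prelim}, we use both signs in Section \ref{Sec:Vortices} to construct nondegenerate point vortex equilibria with prescribed streamlines. In Section \ref{Sec:Fixed} we place such an equilibrium in a large disk of vorticity $2\Omega$. This gives a fixed point problem for a vorticity with values $0$, $2\Omega$ and $1$, and we show that its degree is nonzero. We then replace the value $2\Omega$ by thin layers along the unknown streamlines, leaving out every layer that comes close to a critical level. The error caused by these omissions is not small in general. It is small at fixed points, by Sard's theorem in Sobolev spaces, and this is enough to preserve the degree. Section \ref{Sec:Regularity} deals with regularity and shape, and proves Proposition \ref{obstruction}. No step uses a computer.

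\section{Preliminaries}\label{Sec:Prelim}

We identify $\R^2$ with $\mathbb C$ and $\T$ with the unit circle, and we write $\|\cdot\|$ for the supremum norm on $\T$. We denote by $\cG$ the group of the four maps $z\mapsto\pm z$, $z\mapsto\pm\bar z$.

\subsection{Point vortices}

Consider a finite set of indices on which $\cG$ acts. A \emph{configuration} consists of distinct points $z_j$ and nonzero real strengths $\Gamma_j$ such that $z_{gj}=gz_j$ and $\Gamma_{gj}=\Gamma_j$ for $g\in\cG$. All our configurations have this symmetry. We set
\[
u(z)=\sum_j\Gamma_j\log|z-z_j|,\qquad W(z)=2\partial_zu=\sum_j\frac{\Gamma_j}{z-z_j},\qquad V_j=\sum_{i\ne j}\frac{\Gamma_i}{z_j-z_i}.
\]
We call $u$ the stream function. Note that $\overline{V_j}$ is the gradient of $u-\Gamma_j\log|z-z_j|$ at $z_j$. The family $V=(V_j)$ belongs to the real vector space $\cV$ of complex families satisfying $V_{gj}=gV_j$.

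\begin{definition}
A configuration is an \emph{equilibrium} if $V=0$. An equilibrium is \emph{nondegenerate} if the differential of $V$ with respect to the positions and the strengths is onto $\cV$.
\end{definition}

Changing the sign of all the strengths preserves both properties.

\subsection{Level curves}

We say that $f\in C^1(\{\frac12\le|\xi|\le2\})$ is \emph{admissible} if $|\partial_\theta f|<\frac1{20}|\partial_rf|$ everywhere, where $\xi=re^{i\theta}$. This is an open condition in $C^1$.

\begin{lemma}\label{graph}
If $f$ is admissible, there is a unique $h=\cH[f]\in C(\T)$ with zero mean and $\|h\|<\frac12$ such that $f$ is constant on the curve $r=1+h(\theta)$. It is of class $C^1$ and satisfies
\[
\|h'\|\le\frac1{20},\qquad \|h\|\le\frac{\osc_{\T}f}{\min|\partial_rf|}.
\]
The map $\cH$ is continuous from $C^1$ to $C(\T)$.
\end{lemma}

\begin{proof}
The level curve through a point of $\T$ is a polar graph of slope less than $\frac1{20}$. It stays in the annulus for a full turn, and it closes up because $f$ is strictly monotone on rays. Its mean radius is a continuous and strictly monotone function of the level. The curves at the levels $\min_\T f$ and $\max_\T f$ lie on opposite sides of $\T$, so exactly one level between these two gives mean radius $1$. Every graph with mean radius $1$ meets $\T$, which proves uniqueness and the second bound. Continuity follows from uniqueness and the Arzel\`a--Ascoli theorem.
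\end{proof}

\subsection{Quoted results}

We use the Leray--Schauder degree, with its homotopy and reduction properties \cite[Section 8]{Dei}, and the following two theorems.

\begin{theorem}[\cite{DeP}, see also \cite{Fig}]\label{sard}
If $\Psi\in W^{2,p}_{\rm loc}(\R^2)$ with $p>2$, then the set of critical values of $\Psi$ has measure zero.
\end{theorem}

\begin{theorem}[A case of {\cite[Theorem 3.1$'$]{KNS}}]\label{kns}
Let $\Psi$ be $C^1$ near a $C^2$ arc, and $C^2$ up to the arc from each side. Suppose that $\Delta\Psi$ is constant on each side, and that on the arc $\Psi$ is constant and $\nabla\Psi\ne0$. Then the arc is analytic.
\end{theorem}

\section{Point vortex equilibria with prescribed streamlines}\label{Sec:Vortices}

Let $Q_1,\dots,Q_J$ be Jordan domains with analytic boundaries, whose closures are disjoint and lie in the open first quadrant. Let $Q_{J+1},\dots,Q_{4J}$ be their images under $\cG$. The choices below are made for $j\le J$ and extended by symmetry.

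If $\varphi$ maps $Q_j$ conformally onto the unit disk, the conformal radius $(1-|\varphi|^2)/|\varphi'|$ does not depend on $\varphi$ and vanishes on $\partial Q_j$. Let $p_j\in Q_j$ be a point where it is maximal, and let $\varphi_j$ be such a map with $\varphi_j(p_j)=0$. The condition that $p_j$ be a critical point reads
\begin{equation}\label{center}
\varphi_j''(p_j)=0.
\end{equation}
Each $\varphi_j$ extends conformally across $\partial Q_j$. Fix $\varrho_0>0$ so small that the sets $Q_j'=\{|\varphi_j|\le e^{\varrho_0}\}$ are disjoint closed Jordan domains inside the domains of these extensions, and put
\[
K_j=\{e^{-\varrho_0}\le|\varphi_j|\le e^{\varrho_0}\}.
\]
This section is devoted to the following result, which is proved in Section \ref{gluing}.

\begin{proposition}\label{equilibrium}
For every $\delta>0$ there is a nondegenerate equilibrium, with positive total strength and no vortex in any $K_j$, whose stream function satisfies $\big|\nabla u-\nabla\log|\varphi_j|\big|<\delta$ on each $K_j$.
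\end{proposition}

\subsection{Equilibria in a polynomial field}

Given an odd polynomial $H$ with real coefficients, define
\[
Y_j(\zeta)=\sum_{i\ne j}\frac1{\zeta_j-\zeta_i}+H(\zeta_j),\qquad \zeta=(\zeta_1,\dots,\zeta_{4J}).
\]
The zeros of $Y$ are the equilibria of $4J$ unit vortices in the external field $H$.

\begin{lemma}\label{runge}
For every $\delta>0$ there is such an $H$ for which $Y(p)=0$, the matrix $dY(p)$ is invertible, and
\[
\Big|\sum_i\frac1{z-p_i}+H(z)-\frac{\varphi_j'(z)}{\varphi_j(z)}\Big|<\delta\qquad\text{on each }K_j.
\]
\end{lemma}

\begin{proof}
Let $f=\varphi_j'/\varphi_j-\sum_i(z-p_i)^{-1}$ near $Q_j'$. This function is holomorphic near $\bigcup_jQ_j'$ and commutes with $\cG$. By \eqref{center},
\[
f(p_j)=-\sum_{i\ne j}\frac1{p_j-p_i}.
\]
The complement of $\bigcup_jQ_j'$ is connected, so by Runge's theorem $f$ is a uniform limit of polynomials on this set. Adding small interpolation polynomials, we may assume that they agree with $f$ at all the $p_j$. Replacing each approximant $H$ by $\frac14\sum_{g\in\cG}g^{-1}\circ H\circ g$, we may also assume that it is odd and real. This gives the estimate and $Y(p)=0$.

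By interpolation and the same averaging, there is an odd real polynomial $\tilde H$ with $\tilde H(p_j)=0$ and $\tilde H'(p_j)=1$ for all $j$. Adding $s\tilde H$ to $H$ preserves $Y(p)=0$ and adds $s$ times the identity to $dY(p)$. It remains to take a small real $s\ne0$.
\end{proof}

\subsection{Unfolding two nested polygons}

The field $H$ must now be generated by vortices at rest. Fix an even integer $d\ge2$ and write
\[
m=2d+2,\qquad \nu=\frac{m-1}{2m},\qquad w=z^m.
\]
For $0<\sigma<1$ let $t=(1-\sigma)/\sigma$. Place vortices of strength $a$ at the roots of $w=1$ (the first polygon) and of strength $b$ at the roots of $w=-t$ (the second). Then
\begin{equation}\label{polygons}
W(z)=mz^{m-1}\Big(\frac a{w-1}+\frac b{w+t}\Big),\qquad
\frac{z_jV_j}{m}=\begin{cases}a\nu+b\sigma&\text{on the first polygon},\\ b\nu+a(1-\sigma)&\text{on the second}.\end{cases}
\end{equation}
Since $\nu<\frac12$, we obtain an equilibrium $q_*$ by choosing
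\[
\sigma\in(\tfrac12,1),\qquad \sigma(1-\sigma)=\nu^2,\qquad a=1,\qquad b=-\nu/\sigma.
\]
Its total strength $m(1-\nu/\sigma)$ is positive.

For a configuration $q$ near $q_*$, the field $W_q$ is odd and real. Hence
\[
W_q(z)=\sum_{l=2,4,\dots}c_l(q)z^{l-1},\qquad c_l(q)\in\R,
\]
near the origin. Let $c=(c_2,c_4,\dots,c_d)$. By \eqref{polygons}, $c(q_*)=0$.

\begin{lemma}\label{unfolding}
The differential of $q\mapsto(V(q),c(q))$ at $q_*$ is onto $\cV\times\R^{d/2}$.
\end{lemma}

\begin{proof}
\textbf{First Step: variations as rational functions.}
A variation of the configuration is determined by the corresponding variation of the field,
\[
\dot W=\sum_j\Big(\frac{\dot\Gamma_j}{z-z_j}+\frac{\Gamma_j\dot z_j}{(z-z_j)^2}\Big).
\]
Let $E$ be the space of odd real rational functions that vanish at infinity and whose only poles, of order at most two, are at the $z_j$. The variations are exactly the elements of $E$ with real residues. Differentiating the identity $\Res_{z_j}W^2=2\Gamma_jV_j$ at the equilibrium gives
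\begin{equation}\label{residue}
\Gamma_j\dot V_j=\Res_{z_j}(W\dot W).
\end{equation}

The space $E$ is the direct sum of the four-dimensional spaces
\[
E_l=\Big\{\frac{z^{l-1}P(w)}{(w-1)^2(w+t)^2}:\ P\in\R[w],\ \deg P\le3\Big\},\qquad l=2,4,\dots,m.
\]
Let $f\in E_l$ and let $z_j$ lie on the $i$-th polygon. The substitution $z=z_j\xi$ shows that
\[
\Res_{z_j}f=\alpha_iz_j^l,\qquad \Res_{z_j}(Wf)=\beta_iz_j^{l-1},
\]
where $\alpha_i$ and $\beta_i$ are real and depend only on $f$ and $i$.

\textbf{Second Step: for $2\le l\le m-2$, the map $f\mapsto(\alpha,\beta)$ is a bijection from $E_l$ to $\R^4$.}
It suffices to prove that it is injective. If $\alpha=0$, then $f$ has a rational primitive $F$ with simple poles that vanishes at infinity. By rotational symmetry,
\[
F=z^l\Big(\frac{x_1}{w-1}+\frac{x_2}{w+t}\Big).
\]
Put $\kappa=l/m$ and $\lambda=\kappa(1-\kappa)$. Near a vertex of the first polygon we use the coordinate $y=w-1$. Up to nonzero constant factors,
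\begin{align*}
W&=(1+y)^{2\nu}\Big(\frac1y-\frac\nu{1+\sigma y}\Big)=\frac1y+\nu-\nu(1-\sigma)y+O(y^2),\\
F&=(1+y)^\kappa\Big(\frac{x_1}y+\frac{\sigma x_2}{1+\sigma y}\Big)=\frac{x_1}y+\const+\Big(-\frac\lambda2x_1+\sigma(\kappa-\sigma)x_2\Big)y+O(y^2).
\end{align*}
On the second polygon we write $w=-t(1+y)$. The same expansions hold there, with $\sigma$ replaced by $1-\sigma$ and with $x_1,x_2$ interchanged. The residues of $W\,dF$ therefore vanish if and only if
\[
\begin{pmatrix}\nu(1-\sigma)-\frac\lambda2&\sigma(\kappa-\sigma)\\[2pt](1-\sigma)(\kappa-1+\sigma)&\nu\sigma-\frac\lambda2\end{pmatrix}\begin{pmatrix}x_1\\x_2\end{pmatrix}=0.
\]
Since $\sigma(1-\sigma)=\nu^2$, the determinant is
\[
\nu^4-\frac{\nu\lambda}2+\frac{\lambda^2}4-\nu^2(\nu^2-\lambda)=\frac\lambda4\Big(\kappa(1-\kappa)-\frac1m\Big(1-\frac1m\Big)\Big).
\]
It is positive for $2\le l\le m-2$. Hence $\alpha=\beta=0$ forces $f=0$.

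\textbf{Third Step: $dV$ is onto.}
On each polygon, an element of $\cV$ is interpolated by a unique polynomial of degree less than $m$, which is odd and real by symmetry. Thus $\cV$ is spanned by the families $(\beta_iz_j^{l-1})$ with $l=2,4,\dots,m$. Those with $l\le m-2$ are in the range of $dV$, by \eqref{residue} and the second step with $\alpha=0$. Those with $l=m$ are the families for which $z_jV_j$ is a real constant on each polygon. They are obtained by varying $(b,\sigma)$ in \eqref{polygons}, because the corresponding Jacobian is $-a\sigma-b\nu=1-2\sigma\ne0$.

\textbf{Fourth Step: $dc$ maps $\ker dV$ onto $\R^{d/2}$.}
Fix an even $l$ with $2\le l\le d$, and let
\[
f=2z^{l+1-m}W'+(l+1-m)z^{l-m}W.
\]
By \eqref{polygons}, $f\in E_l$. The product $Wf=(z^{l+1-m}W^2)'$ has no residues. Near the origin we have $W=c_mz^{m-1}+O(z^{2m-1})$ with $c_m=m(b/t-1)\ne0$, so
\[
f=(m+l-1)c_mz^{l-1}+O(z^{m+l-1}).
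\]
The residues $\alpha_iz_j^l$ of $f$ need not be real. However, on each polygon $z_j^{m-l}$ is a fixed nonzero real multiple of $\bar z_j^{\,l}$. By the second step there is $\tilde f\in E_{m-l}$ with residues $\alpha_i\bar z_j^{\,l}$ and such that $W\tilde f$ has no residues. Then $f+\tilde f$ has real residues, and by \eqref{residue} it is a variation in $\ker dV$. Since $\tilde f=O(z^{m-l-1})$ and $m-l\ge d+2$, this variation changes $c_l$ and no other component of $c$.
\end{proof}

\subsection{Joining the two scales}\label{gluing}

\begin{proof}[Proof of Proposition \ref{equilibrium}]
Write the polynomial of Lemma \ref{runge} as $H=\sum_{l=2,4,\dots,d}H_lz^{l-1}$, and take the polygons associated with this $d$. Let $\ell>0$ be small, let $q=(z_i,\Gamma_i)$ be close to $q_*$, and let $\zeta$ be a symmetric family of points close to $p$. Consider the configuration made of unit vortices at the points $\zeta_j$ and vortices of strength $\ell^{-d-1}\Gamma_i$ at the points $z_i/\ell$. For bounded $z$, the field of the latter is
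\[
\ell^{-d}W_q(\ell z)=\sum_{l\le d}\ell^{l-d-1}c_l(q)z^{l-1}+\ell\rho(\ell,q,z),
\]
where $\rho$ is smooth up to and including $\ell=0$. We impose the equations
\begin{align*}
F^1_i&:=V_i(q)+\ell^{d+1}\sum_j(z_i-\ell\zeta_j)^{-1}=0,\\
F^2_l&:=c_l(q)-\ell^{d+1-l}H_l=0,\qquad l=2,4,\dots,d,\\
F^3_j&:=Y_j(\zeta)+\ell\rho(\ell,q,\zeta_j)=0.
\end{align*}
At $\ell=0$ they are solved by $(q_*,p)$. By Lemmas \ref{runge} and \ref{unfolding}, the differential of $(F^1,F^2,F^3)$ in $(q,\zeta)$ is onto at that point, as a map between the symmetric spaces. The implicit function theorem gives solutions for small $\ell>0$. They converge to $(q_*,p)$, and the differential is still onto at them.

For the full configuration, the quantities $V$ at the outer and inner vortices are
\[
\ell^{-d}F^1_i\qquad\text{and}\qquad F^3_j+\sum_{l\le d}\ell^{l-d-1}F^2_l\,\zeta_j^{l-1},
\]
respectively. They vanish at our solutions. On $\ker dF^2$ their differential is $(\ell^{-d}dF^1,dF^3)$, which is onto. We have therefore found a nondegenerate equilibrium, and its total strength is positive. As $\ell\to0$, its field converges to $\sum_i(z-p_i)^{-1}+H(z)$ uniformly on each $K_j$. The estimate of Lemma \ref{runge} finishes the proof.
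\end{proof}

\section{Solving the fixed point equation}\label{Sec:Fixed}

We now show that a point vortex equilibrium with strengths of both signs is reproduced, after rescaling, by the relative flow of V-states. The proof is completed in Section \ref{conclusion}.

\begin{theorem}\label{lamination}
Let $0<\Omega<\frac12$. Let $u$ be the stream function of a nondegenerate equilibrium with negative total strength, let $K$ be a compact set containing no vortex, and let $\delta>0$. There exist $\eps>0$, a harmonic function $\Psi_*$ in a neighborhood $K'$ of $K$, and V-states $D_n$ rotating about the origin with angular velocity $\Omega$, indexed by an infinite set of positive integers, such that the functions $\Psi_n=\Psi_{D_n}$ have the following properties.
\begin{enumerate}
\item The $\Psi_n$ are bounded in $C^{1,1/2}(K')$ and converge to $\Psi_*$ in $C^1(K')$. Moreover, $|\eps^{-2}\nabla\Psi_*-\nabla u|<\delta$ on $K$.
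\item $\nabla\Psi_n\ne0$ on $\partial D_n$.
\item $D_n\cap K'=\{x\in K':\Psi_n(x)\in S_n\}$, where
\begin{equation}\label{Sn}
S_n=\bigcup_{i\in\mathbb Z}\Big(\frac in,\frac{i+2\Omega\chi_{n,i}}n\Big),\qquad 0\le\chi_{n,i}\le1.
\end{equation}
For almost every $s\in\R$ we have $\chi_{n,\lfloor ns\rfloor}=1$ for all large $n$.
\end{enumerate}
\end{theorem}

\subsection{A problem with three values of the vorticity}

Number the vortices $j=1,\dots,N$. By nondegeneracy there is a smooth family of configurations $(z_j(v),\Gamma_j(v))$, defined for small $v\in\cV$, that equals the given one at $v=0$ and satisfies $\overline{V_j}=v_j$. We omit the argument $v$ and set
\[
\mu_j=\begin{cases}1-2\Omega&\text{if }\Gamma_j>0,\\-2\Omega&\text{if }\Gamma_j<0,\end{cases}\qquad a_j=(2\Gamma_j/\mu_j)^{1/2}.
\]

Let $\mathcal C_0\subset C(\T)$ be the space of real functions with zero mean. Let $\mathcal C_1\subset\mathcal C_0$ be the subspace in which the Fourier modes $\pm1$ also vanish, and let $\Pi:\mathcal C_0\to\mathcal C_1$ be the projection that removes these two modes. Our unknown is
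\[
X=(v,h_0,h_1,\dots,h_N)\in\cV\times\mathcal C_0\times\mathcal C_1^N,
\]
subject to the symmetry conditions $h_0\circ g=h_0$ and $h_{gj}\circ g=h_j$ for $g\in\cG$. In this Banach space we take
\[
\cO=\big\{|v|<\eps^{1/2},\quad\|h_0\|<\eps^5,\quad\|h_j\|<\eps\ \text{ for }1\le j\le N\big\}.
\]
Write $B(h)=\{re^{i\theta}:0\le r<1+h(\theta)\}$. For small $\eps$ and $X\in\overline\cO$, define
\[
B_0=\eps^{-1}B(h_0),\qquad B_j=z_j+\eps a_jB(h_j),\qquad A_X=B_0\setminus\bigcup_{j\ge1}\overline{B_j},
\]
and
\[
\omega_X=2\Omega\one_{B_0}+\sum_{j\ge1}\mu_j\one_{B_j},\qquad \Psi_X=\Phi*\omega_X-\frac\Omega2|x|^2.
\]
The vorticity $\omega_X$ equals $2\Omega$ on $A_X$, and it equals $0$ or $1$ almost everywhere else. In particular, $\Psi_X$ is harmonic in $A_X$. We want $\Psi_X$ to be constant on each of the curves $\partial B_0,\dots,\partial B_N$.

To describe $\Psi_X$ near these curves we use the functions
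\[
U=2\Phi*\one_{B(0)}=\begin{cases}\frac12(r^2-1),&r\le1,\\ \log r,&r\ge1,\end{cases}\qquad U_0=U-\tfrac12(r^2-1),\qquad P[h]=2\Phi*(\one_{B(h)}-\one_{B(0)}),
\]
and the operator
\[
\cK h(\theta)=-\frac1\pi\int_\T\log|e^{i\theta}-e^{i\phi}|\,h(\phi)\,d\phi.
\]
This operator is compact on $C(\T)$. It annihilates constants and multiplies the Fourier mode $l\ne0$ by $1/|l|$. Hence $I-\cK$ is invertible on $\mathcal C_1$. In the estimates below, the implicit constants do not depend on $\eps$ or on $X\in\overline\cO$.

\begin{lemma}\label{expansions}
On every fixed compact set that contains no vortex of the given equilibrium,
\begin{equation}\label{far}
\eps^{-2}\nabla\Psi_X=\nabla u+O(\eps^{1/2}).
\end{equation}
On the annulus $\frac12\le|\xi|\le2$, up to additive constants,
\begin{align}
f_j(\xi)&:=\eps^{-2}\Psi_X(z_j+\eps a_j\xi)=\Gamma_j\big(U+P[h_j]\big)+\eps a_j\,v_j\cdot\xi+O_{C^1}(\eps^2),\qquad j\ge1,\label{fj}\\
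f_0(\xi)&:=\eps^{-2}\Psi_X(\xi/\eps)=\Lambda\big(U_0+P[h_0]\big)+R-M\log|\xi|.\label{f0}
\end{align}
Here $\Lambda=\Omega\eps^{-4}$, the number $M=M(X)$ is bounded above and below by positive constants, and $R$ has zero mean on $\T$ and satisfies $\|R\|_{C^2}=O(\eps^2)$.
\end{lemma}

\begin{proof}
By scaling, up to an additive constant,
\[
\eps^{-2}\Psi_X(x)=\Lambda\big(U_0+P[h_0]\big)(\eps x)+\sum_{j\ge1}\Gamma_j\big(U+P[h_j]\big)\Big(\frac{x-z_j}{\eps a_j}\Big).
\]
We apply Lemma \ref{potential}(1). For $|x|\le1/(2\eps)$, the gradient of the first term is $O(\Lambda\eps\cdot\eps^5)=O(\eps^2)$. At a fixed distance from $z_j$, the gradient of the $j$-th summand is $\Gamma_j\nabla\log|x-z_j|+O(\eps)$. Since $|v|\le\eps^{1/2}$, this proves \eqref{far}. It also shows that on $|x-z_j|\le2\eps a_j$ the terms other than the $j$-th summand have total gradient $v_j+O(\eps)$, which proves \eqref{fj}.

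In the variable $\xi=\eps x$, the sum over $j$ is the logarithmic potential of a measure of bounded total variation supported in $|\xi|\le C\eps$. The dipole moment of this measure vanishes by symmetry. Its multipole expansion gives \eqref{f0}, with
\[
M=-\frac1{2\pi\eps^2}\sum_{j\ge1}\mu_j|B_j|=-\sum_{j\ge1}\Gamma_j+O(\eps).\qedhere
\]
\end{proof}

For $0\le s\le1$ let $f_0^s=sf_0-(1-s)M\log|\xi|$. By Lemma \ref{potential}(1), the gradients of $P[h_j]$ for $j\ge1$ and of $\Lambda P[h_0]$ are $O(\eps|\log\eps|)$. On the annulus we also have $U'\ge\frac12$ and $U_0'\le0$. Therefore each of the functions $f_j$ and $f_0^s$ satisfies
\begin{equation}\label{margin}
|\partial_rf|\ge c>0,\qquad|\partial_\theta f|\le C\eps|\log\eps|,
\end{equation}
and is admissible for small $\eps$. Let $\hat h_j=\cH[f_j]$ for $0\le j\le N$. For $j\ge1$ define $\hat v_j\in\R^2$ by
\[
\hat h_j=\Pi\hat h_j-\frac{\eps a_j}{\Gamma_j}\,\hat v_j\cdot e^{i\theta}.
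\]
The fixed point map is
\begin{equation}\label{T}
T(X)=\big(v-\hat v,\ \hat h_0,\ \Pi\hat h_1,\dots,\Pi\hat h_N\big).
\end{equation}
The map $X\mapsto\omega_X$ is continuous into $L^4$, so $X\mapsto\Psi_X$ is continuous into $C^1_{\rm loc}$. By Lemma \ref{graph}, $T$ is continuous, compact, and preserves the symmetry conditions. At a fixed point we have $\hat v=0$, and hence $\hat h_j=h_j$ for all $j$. This says that every $\partial B_j$ is a regular level curve of $\Psi_X$.

\subsection{Computing the degree}

\begin{proposition}\label{degree}
If $\eps$ is small, then $T$ has no fixed point on $\partial\cO$ and $\deg(I-T,\cO,0)\ne0$.
\end{proposition}

\begin{proof}
Let $j\ge1$. By \eqref{fj} and Lemma \ref{potential}(1), $\osc_\T f_j=O(\eps)$, so $\|\hat h_j\|=O(\eps)$ by Lemma \ref{graph}. We evaluate \eqref{fj} on the curve $r=1+\hat h_j$ and use Lemma \ref{potential}(2) with $\rho=C\eps$. This gives
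\[
\Gamma_j(\hat h_j-\cK h_j)+\eps a_j\,v_j\cdot e^{i\theta}=\const+O(\eps^2).
\]
The left-hand side has zero mean, so the constant is $O(\eps^2)$. Consequently,
\begin{equation}\label{linear}
\Pi\hat h_j=\cK h_j+O(\eps^2),\qquad \hat v=v+O(\eps).
\end{equation}

Consider the compact homotopy
\[
T_s(X)=\Big(s(v-\hat v),\ \cH[f_0^s],\ \big(s\Pi\hat h_j+(1-s)\cK h_j\big)_{j\ge1}\Big),\qquad0\le s\le1.
\]
Let $X\in\overline\cO$ be a fixed point of $T_s$. By \eqref{linear}, $v=O(\eps)$ and $(I-\cK)h_j=O(\eps^2)$. Thus $\|h_j\|=O(\eps^2)$ for $j\ge1$.

Next, $f_0^s$ is constant on the curve $r=1+h_0$. We use \eqref{f0}, the bound $|U_0|\le C(r-1)^2$, and Lemma \ref{potential}(2) with $\rho=\eps^5$. After subtracting the mean we obtain
\[
(M+s\Lambda\cK)h_0=sR|_\T+O(\Lambda\eps^{10}+\eps^7)=sR|_\T+O(\eps^6).
\]
Lemma \ref{resolvent} then gives
\[
\|h_0\|\le C\Lambda^{-1}\|R\|_{C^2}+C\eps^6=O(\eps^6).
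\]
Hence $X\notin\partial\cO$ if $\eps$ is small. Finally, $T_1=T$, while $T_0(X)=(0,0,(\cK h_j)_{j\ge1})$ is linear and $I-T_0$ is invertible. The degree is therefore $\pm1$.
\end{proof}

\subsection{Lamination}

We now fix $\eps$ so small that Proposition \ref{degree} holds and the error in \eqref{far} is less than $\delta$ on $K$. We also require that a fixed open neighborhood $K'$ of $K$ be contained in $A_X$ for all $X\in\overline\cO$. From here on, constants may depend on $\eps$.

Let $\cB$ be the closed disk $|x|\le2/\eps$. Fix a continuous function $\chi:[0,\infty)\to[0,1]$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Given $\Psi\in C^1(\cB)$ and $n\ge1$, put
\[
I_{n,i}=\Big[\frac in,\frac{i+1}n\Big],\qquad d_{n,i}=\min_{x\in\cB}\big(\dist(\Psi(x),I_{n,i})+|\nabla\Psi(x)|\big),\qquad\chi_{n,i}=\chi(nd_{n,i}).
\]
Let $S_n[\Psi]$ be the set \eqref{Sn} with these numbers, and let
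\[
L_n[\Psi]=\{x\in\cB:\Psi(x)\in S_n[\Psi]\}.
\]
If the $i$-th interval of $S_n[\Psi]$ is nonempty, then $d_{n,i}>0$. In that case $I_{n,i}$ contains no critical value of $\Psi$.

\begin{lemma}\label{layers}
\begin{enumerate}
\item For each $n$, the map $\Psi\mapsto\one_{L_n[\Psi]}$ is continuous from $C^1(\cB)$ to $L^1(\cB)$.
\item Suppose that $\Psi_n\to\Psi$ in $C^1(\cB)$ along a sequence $n\to\infty$, and let $Z$ be the compact set of critical values of $\Psi$ on $\cB$. If $I$ is a compact interval disjoint from $Z$, then for large $n$ we have $\chi_{n,i}[\Psi_n]=1$ whenever $I_{n,i}$ meets $I$. Moreover, $\one_{L_n[\Psi_n]}\to2\Omega$ weakly-$*$ in $L^\infty(\{x\in\cB:\Psi(x)\notin Z\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Proof of (1):}
Near a given $\Psi$ only finitely many indices $i$ matter, and each $d_{n,i}$ is continuous. If $nd_{n,i}<1$, the $i$-th layer is empty for all nearby functions. Otherwise the values in $I_{n,i}$ are regular, so the two level sets that bound the layer have measure zero. Off these sets the characteristic function of the layer depends continuously on $\Psi$ at each point, and dominated convergence applies.

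\textbf{Proof of (2):}
The continuous function $\dist(\Psi,I)+|\nabla\Psi|$ has a positive minimum $c$ on $\cB$. For large $n$ it follows that $d_{n,i}[\Psi_n]\ge c/2\ge2/n$ for all the indices in question.

Let $x_0$ be an interior point of $\cB$ with $\Psi(x_0)\notin Z$. After a rotation, $\partial_2\Psi>0$ on a small closed square around $x_0$ whose image under $\Psi$ avoids $Z$. For large $n$ we have $\one_{L_n[\Psi_n]}=b(n\Psi_n)$ on this square, where $b$ is the $1$-periodic extension of $\one_{(0,2\Omega)}$. If $\phi$ is continuous and compactly supported in the open square, then
\[
\int\phi\,\big(b(n\Psi_n)-2\Omega\big)\,dx=\iint\phi_n(x_1,s)\,\big(b(ns)-2\Omega\big)\,dx_1\,ds.
\]
Here $\phi_n$ is $\phi/\partial_2\Psi_n$, written in the coordinates $(x_1,s)=(x_1,\Psi_n(x))$ and extended by zero. The $\phi_n$ converge uniformly and are supported in a fixed compact set. Since $b-2\Omega$ has zero mean, the integral tends to zero.
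\end{proof}

We add a second unknown, a $\cG$-invariant function $e\in C^1(\cB)$, which will be the potential of the lamination error. By \eqref{margin} there is $\tau>0$ such that, for $\|e\|_{C^1}\le\tau$, the functions $f_0,\dots,f_N$ remain admissible when $\Psi_X$ is replaced by $\Psi_X+e$. Formula \eqref{T} then defines a continuous compact map $T(X,e)$ on the closure of
\[
\cU=\cO\times\{\|e\|_{C^1}<\tau\},
\]
with $T(X,0)=T(X)$. For $0\le t\le1$ set
\[
g_n(X,e)=\one_{A_X}\big(\one_{L_n[\Psi_X+e]}-2\Omega\big),\qquad \mathcal T_{n,t}(X,e)=\big(T(X,e),\ t\,\Phi*g_n(X,e)\big).
\]
We have $|g_n|\le1$, and convolution with $\Phi$ is compact from $L^4(\cB)$ to $C^1(\cB)$. By Lemma \ref{layers}(1), $\mathcal T_{n,t}$ is a compact homotopy on $\overline\cU$ for each $n$.

The function $\Phi*g_n(X,e)$ need not be small on all of $\overline\cU$, because $\Psi_X+e$ may be nearly constant on an open set. The next lemma, which is the main point of this section, shows that this causes no harm at fixed points.

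\begin{lemma}\label{key}
Let $(X_n,e_n)\in\overline\cU$ be a fixed point of $\mathcal T_{n,t_n}$, with $t_n\in[0,1]$, along a sequence $n\to\infty$. Then a subsequence converges to a point $(X,0)$ with $T(X)=X$.
\end{lemma}

\begin{proof}
Since $T$ is compact, we may assume that $X_n\to X$. We may also assume that $t_ng_n(X_n,e_n)\to g$ weakly-$*$ in $L^\infty$. Then $e_n\to\Phi*g$ in $C^1(\cB)$, and $\Psi_{X_n}+e_n$ converges in $C^1(\cB)$ to
\[
\Psi=\Psi_X+\Phi*g\in W^{2,4}_{\rm loc}(\R^2).
\]
Since $\one_{A_{X_n}}\to\one_{A_X}$ in $L^1$, we have $g=0$ almost everywhere outside $A_X$. In $A_X$ the function $\Psi_X$ is harmonic, so $g=\Delta\Psi$ there. Let $Z$ be the set of critical values of $\Psi$ on $\cB$. We split $A_X$ into three parts.
\begin{itemize}
\item On $\{\Psi\notin Z\}$, Lemma \ref{layers}(2) gives $g=0$ almost everywhere.
\item On $\{\nabla\Psi=0\}$ we have $D^2\Psi=0$ almost everywhere, by \cite[Lemma 7.7]{GT} applied to $\partial_1\Psi$ and $\partial_2\Psi$. Hence $g=\Delta\Psi=0$ almost everywhere on this part too.
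\item The set $\{\Psi\in Z,\ \nabla\Psi\ne0\}$ has measure zero. Indeed, $Z$ is a null set by Theorem \ref{sard}, and $\Psi$ is a local $C^1$ coordinate near each point of this set.
\end{itemize}
Thus $g=0$ and $e_n\to0$. Passing to the limit in $X_n=T(X_n,e_n)$ gives $X=T(X)$.
\end{proof}

\begin{proposition}\label{fixed}
For all large $n$, the map $\mathcal T_{n,1}$ has a fixed point in $\cU$.
\end{proposition}

\begin{proof}
Suppose that for infinitely many $n$ some $\mathcal T_{n,t}$ has a fixed point on $\partial\cU$. By Lemma \ref{key} there is $(X,0)\in\partial\cU$ with $T(X)=X$. Then $X\in\partial\cO$, which contradicts Proposition \ref{degree}. For large $n$ we can therefore use the homotopy and reduction properties of the degree:
\[
\deg(I-\mathcal T_{n,1},\cU,0)=\deg(I-\mathcal T_{n,0},\cU,0)=\deg(I-T,\cO,0)\ne0.\qedhere
\]
\end{proof}

\subsection{From the fixed point to the V-state}\label{conclusion}

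\begin{proof}[Proof of Theorem \ref{lamination}]
Let $(X_n,e_n)$ be given by Proposition \ref{fixed}. By Lemma \ref{key} we may pass to a subsequence converging to some $(X_*,0)$. We put
\[
\Psi_*=\Psi_{X_*},\qquad \omega_n=\omega_{X_n}+g_n(X_n,e_n),\qquad \Psi_n=\Phi*\omega_n-\frac\Omega2|x|^2.
\]
On $\cB$ we have $\Psi_n=\Psi_{X_n}+e_n$. On $A_{X_n}$ we have $\omega_n=\one_{L_n[\Psi_n]}$, so $\omega_n$ takes only the values $0$ and $1$ almost everywhere.

Let $\Sigma$ be the union of the curves $\partial B_0,\dots,\partial B_N$ and of the sets $\overline{A_{X_n}}\cap\{\Psi_n=s\}$, where $s$ runs over the endpoints of the nonempty intervals of $S_n[\Psi_n]$. Only finitely many of these sets are nonempty, and each such $s$ is a regular value of $\Psi_n$ on $\cB$. Each $\partial B_j$ is a regular level curve of $\Psi_n$, because $X_n=T(X_n,e_n)$. Hence $\nabla\Psi_n\ne0$ on $\Sigma$, and near each of its points $\Sigma$ coincides with the level curve through that point.

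It follows that $\Sigma$ is a compact $C^1$ one-dimensional manifold without boundary, that is, a finite union of disjoint Jordan curves. The function $\omega_n$ is locally constant off $\Sigma$. Let $D_n$ be the interior of the closure of $\{\omega_n=1\}\setminus\Sigma$. Then $\one_{D_n}=\omega_n$ almost everywhere, and $\partial D_n$ is the union of those curves of $\Sigma$ across which $\omega_n$ jumps. Thus $D_n$ is a patch, and $\Psi_{D_n}=\Psi_n$ is constant on each component of its boundary. This shows that $D_n$ is a V-state and proves (2).

The $\omega_n$ are uniformly bounded and supported in $\cB$, so the $\Psi_n$ are bounded in $W^{2,4}(\cB)\subset C^{1,1/2}(\cB)$. The rest of (1) follows from $(X_n,e_n)\to(X_*,0)$ and the choice of $\eps$. The formula in (3) holds because $K'\subset A_{X_n}$ and the intervals of $S_n[\Psi_n]$ have disjoint closures and regular endpoints. The last assertion follows from Lemma \ref{layers}(2) and from Theorem \ref{sard} applied to $\Psi_*$.
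\end{proof}

\section{Further regularity and shape of the solution}\label{Sec:Regularity}

\subsection{Analyticity}

We need bounds on the streamlines that do not deteriorate as the layers become thinner. We get them from a partial hodograph transform, as is done for water waves with vorticity by Constantin--Escher \cite{CE}.

\begin{lemma}\label{hodograph}
Let $\Psi\in W^{2,4}$ solve $\Delta\Psi=F(\Psi)$ in a ball centered at $x_0$, where $F$ is a step function, and let $\nabla\Psi(x_0)\ne0$. Then the level curve through $x_0$ is an analytic graph in a neighborhood of $x_0$. The size of this neighborhood and the $C^k$ norm of the graph are controlled by $k$, the radius of the ball, $\|\Psi\|_{C^{1,1/2}}$, and a lower bound for $|\nabla\Psi(x_0)|$. They do not otherwise depend on $F$.
\end{lemma}

\begin{proof}
Rotate so that $\nabla\Psi(x_0)$ points in the $x_2$ direction. Define $y\in C^{1,1/2}$ locally by $\Psi(x,y(x,s))=s$, so that $y_s>0$ and $\nabla\Psi=(-y_x/y_s,1/y_s)$. If $G$ is a primitive of $F$, then
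\[
\partial_1(\partial_1\Psi\,\partial_2\Psi)+\tfrac12\partial_2\big((\partial_2\Psi)^2-(\partial_1\Psi)^2\big)=\partial_2\big(G(\Psi)\big).
\]
We test this identity with functions of the form $\phi(x_1,\Psi)$ and change variables. The result is
\begin{equation}\label{height}
\partial_x\Big(\frac{y_x}{y_s}\Big)-\partial_s\Big(\frac{1+y_x^2}{2y_s^2}\Big)=-F(s)
\end{equation}
in the sense of distributions. The left-hand side is the Euler--Lagrange operator of $(1+y_x^2)/(2y_s)$, whose Hessian in $(y_x,y_s)$ is positive definite.

The right-hand side of \eqref{height} does not depend on $x$. Therefore the difference quotients of $y$ in $x$ solve homogeneous, uniformly elliptic equations in divergence form with $C^{0,1/2}$ coefficients. The interior estimate \cite[Theorem 8.32]{GT} bounds $y_x$ in $C^{1,1/2}$. Suppose inductively that $\partial_x^ly$ is bounded in $C^{1,1/2}$ for $l\le k$. Then the difference quotients of $\partial_x^ky$ solve equations of the same type, whose right-hand sides are divergences of fields bounded in $C^{0,1/2}$. The same estimate bounds $\partial_x^{k+1}y$ in $C^{1,1/2}$. The function $F$ enters none of these bounds.

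Close to the level $s_0=\Psi(x_0)$, the function $F$ is constant on each side of $s_0$, and $y$ is smooth there. Equation \eqref{height} expresses $y_{ss}$ in terms of $\nabla y$, $\nabla y_x$ and this constant. Hence $y$ is $C^2$ up to the line $s=s_0$ from each side, and $\Psi$ is $C^2$ up to the level curve from each side. Theorem \ref{kns} gives analyticity.
\end{proof}

\begin{proposition}\label{analytic}
The V-states of Theorem \ref{lamination} are analytic.
\end{proposition}

\begin{proof}
At a point of $\partial D_n$ we have $\nabla\Psi_n\ne0$, and $\partial D_n$ is locally a level curve of $\Psi_n$. Near that point, $\Delta\Psi_n=\one_{D_n}-2\Omega$ is therefore a step function of $\Psi_n$, and Lemma \ref{hodograph} applies.
\end{proof}

\subsection{The prescribed components}

\begin{proposition}\label{shape}
Let $\gamma_1,\dots,\gamma_J$ be analytic embeddings that parametrize the boundaries of the domains $Q_1,\dots,Q_J$ of Section \ref{Sec:Vortices}, and let $k\ge1$ and $\eta>0$. Reverse all the strengths in the equilibrium of Proposition \ref{equilibrium}, and apply Theorem \ref{lamination} with $K=\bigcup_jK_j$ and the same $\delta$. If $\delta$ is small and $n$ is large, then $D_n$ has the property stated in Theorem \ref{main}.
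\end{proposition}

\begin{proof}
On $K_j$ we use the coordinates
\[
(\varrho,\theta)\longmapsto\varphi_j^{-1}\big(e^\varrho\varphi_j(\gamma_j(\theta))\big),\qquad|\varrho|\le\varrho_0.
\]
In these coordinates $\log|\varphi_j|=\varrho$, and $\gamma_j$ is the curve $\varrho=0$. The function $-\eps^{-2}\Psi_*-\log|\varphi_j|$ is harmonic near $K_j$, and its gradient has size less than $2\delta$ on $K_j$. By interior estimates it differs from a constant by $O(\delta)$ in $C^k(\{|\varrho|\le\varrho_0/2\})$. The implicit constant depends only on $k$ and the curves.

For small $\delta$ it follows that $\partial_\varrho\Psi_*<0$ on $K_j$. Moreover, for all $s$ in some open interval, the set $K_j\cap\{\Psi_*=s\}$ is a graph $\varrho=y_s(\theta)$ with $\|y_s\|_{C^k}=O(\delta)$. Fix $\delta$ so that these curves are within $\eta/2$ of $\gamma_j$ in $C^k$. Then fix one such $s$ for which the last assertion of Theorem \ref{lamination}(3) holds.

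Let $i=\lfloor ns\rfloor$. Since $\Psi_n\to\Psi_*$ in $C^1$, for large $n$ the set
\[
\Big\{x\in K_j:\ \frac in<\Psi_n(x)<\frac{i+2\Omega}n\Big\}
\]
is an annulus between two graphs, both of which converge uniformly to $y_s$. It is contained in $D_n$ because $\chi_{n,i}=1$. It is a whole component of $D_n$, because the intervals of $S_n$ are separated by gaps of length at least $(1-2\Omega)/n$.

Near $K_j$ we have $\Delta\Psi_n=\one_{S_n}(\Psi_n)-2\Omega$. The functions $\Psi_n$ are bounded in $C^{1,1/2}$, and $|\partial_\varrho\Psi_n|$ is bounded below on $K_j$, uniformly in $n$. By Lemma \ref{hodograph}, the two graphs are bounded in $C^{k+1}$ uniformly in $n$. They therefore converge to $y_s$ in $C^k$, which finishes the proof.
\end{proof}

\subsection{Filled components}

\begin{proof}[Proof of Proposition \ref{obstruction}]
Let $Q$ be the interior of the polygon. Suppose that the conclusion fails. Then there are V-states $D_n$ with angular velocity $\Omega$ and Jordan domains $G_n$ such that $\partial G_n$ is a component of $\partial D_n$, its parametrization converges uniformly to $\gamma$, and $\one_{D_n}$ is constant on $G_n$. Let $\Psi_n$ be the relative stream function of $D_n$ about its center of rotation. In $G_n$ we have
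\[
\Psi_n=\const-\mu_n\phi_n,\qquad\mu_n\in\{1-2\Omega,-2\Omega\},
\]
where $-\Delta\phi_n=1$ in $G_n$ and $\phi_n=0$ on $\partial G_n$.

Let $x\in G_n$ be at distance $d$ from $\partial G_n$. The vorticity in the disk of radius $d$ around $x$ is constant, so its potential is a quadratic polynomial near $x$. Consequently,
\[
|D^3\Psi_n(x)|\le C\int_{|x-y|>d}\frac{dy}{|x-y|^3}\le\frac Cd.
\]

A comparison of winding numbers shows that, for large $n$, $G_n$ contains any given compact subset of $Q$ and is contained in any given neighborhood of $\overline Q$. Since $Q$ satisfies a uniform exterior cone condition, the maximum principle implies that $\phi_n$ converges locally uniformly in $Q$ to the solution $\phi$ of the same Dirichlet problem in $Q$. The derivatives converge too, because $\phi_n-\phi$ is harmonic. Hence
\[
|D^3\phi(x)|\le\frac{C_\Omega}{\dist(x,\partial Q)}.
\]

Take a vertex with interior angle greater than $\pi$, and let $r$ be the distance to it. Integrating the last bound along the bisector shows that $\nabla\phi$ is bounded there, so $\phi\le Cr$ on the bisector. On the other hand, take a slightly narrower sector with the same bisector and with angle $\alpha>\pi$. Comparison with $r^{\pi/\alpha}\sin(\pi\theta/\alpha)$ in this sector gives $\phi\ge cr^{\pi/\alpha}$ on the bisector, with $c>0$. Since $\pi/\alpha<1$, the two bounds are incompatible as $r\to0$.
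\end{proof}

\appendix
\section{Auxiliary Lemmas}

\begin{lemma}\label{potential}
Let $h\in C(\T)$ with $\|h\|\le\rho\le\frac14$.
\begin{enumerate}
\item We have $|\nabla P[h]|\le C\rho|\log\rho|$ everywhere and $|P[h](\xi)|\le C\rho$ for $|\xi|\le2$. If $|\xi|\le\frac12$ or $|\xi|\ge2$, then $|\nabla P[h](\xi)|\le C\rho/(1+|\xi|)$.
\item If $|r-1|\le\rho$, then $|P[h](re^{i\theta})+\cK h(\theta)|\le C\rho^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By definition,
\[
P[h](\xi)=\frac1\pi\int_\T\int_1^{1+h(\phi)}s\log|\xi-se^{i\phi}|\,ds\,d\phi.
\]
For $|s-1|\le\rho$ we have
\[
\int_\T\frac{d\phi}{|\xi-se^{i\phi}|}\le C\Big(1+\log^+\frac1{\big||\xi|-s\big|}\Big).
\]
The same integral is at most $C/(1+|\xi|)$ if $|\xi|\le\frac12$ or $|\xi|\ge2$. For $|\xi|\le2$ we also have $\int_\T\big|\log|\xi-se^{i\phi}|\big|\,d\phi\le C$. Integrating these bounds in $s$ proves (1).

For (2), let $b=|e^{i\theta}-e^{i\phi}|$, so that $|re^{i\theta}-se^{i\phi}|^2=(r-s)^2+rsb^2$. If $|r-1|,|s-1|\le\rho$, then
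\[
\big|s\log|re^{i\theta}-se^{i\phi}|-\log b\big|\le C\rho(1+|\log b|)+C\log\big(1+C\rho^2/b^2\big).
\]
The integral of the right-hand side in $\phi$ is $O(\rho)$. The integration in $s$ contributes another factor $\rho$.
\end{proof}

\begin{lemma}\label{resolvent}
For $M>0$ and $\lambda\ge0$, the operator $M+\lambda\cK$ is invertible on $\mathcal C_0$, and its inverse has norm at most $2/M$. If $\lambda>0$ and $f\in\mathcal C_0\cap C^2(\T)$, then $\|(M+\lambda\cK)^{-1}f\|\le C\lambda^{-1}\|f\|_{C^2}$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
We may assume that $\beta=\lambda/M>0$. The multiplier of the inverse at the mode $l\ne0$ is
\[
\frac1{M+\lambda/|l|}=\frac1M\Big(1-\int_0^\infty\beta e^{-\beta t}e^{-t|l|}\,dt\Big).
\]
The integral is the multiplier of an average of Poisson kernels, which has norm $1$ on $C(\T)$. This proves the first claim. The multiplier is also at most $|l|/\lambda$. By the Cauchy--Schwarz inequality, the Fourier coefficients of $f$ satisfy $\sum_l|l||f_l|\le C\|f''\|_{L^2}$, and the second claim follows.
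\end{proof}

\end{document}
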